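\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bT}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\bI}{\mathbb I}
\newcommand{\bJ}{\mathbb J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
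\newcommand{\fw}{\mathfrak w}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ff}{\mathbf f}
\newcommand{\fg}{\mathbf g}
\newcommand{\bc}{\mathbf c}
\newcommand{\ep}{\varepsilon}
\newcommand{\wep}{\langle\varepsilon\rangle}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Eul}{\mathrm{Eul}}

\title[Odd Artin twists in rank zero]{The Birch and Swinnerton-Dyer conjecture in rank zero for odd Artin twists over totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real number field $F$, and let $\rho$ be an irreducible, totally odd, two-dimensional Artin representation of $F$. We prove that $\rho$ does not occur in the Mordell--Weil group of $E$ when $L(E,\rho,1)\neq0$. For $F=\Q$ this is a theorem of Bertolini, Darmon and Rotger.

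The proof needs no Beilinson--Flach elements. Endoscopic congruences on a definite unitary group attach Selmer classes to the zeros of a Rankin--Selberg $p$-adic $L$-function, and level raising turns this lower bound into an upper bound.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Artin twists, $p$-adic $L$-functions and $p$-adic families}

Let $E$ be an elliptic curve over a number field $F$ and let $\rho$ be a representation of a finite Galois group $\Gal(H/F)$. The equivariant Birch and Swinnerton-Dyer conjecture predicts that $\rho$ does not occur in $E(H)\otimes\C$ if $L(E,\rho,1)\ne0$. Over $\Q$ this was proved by Kato \cite{Kato} for characters, by Bertolini--Darmon--Rotger \cite{BDR} for odd two-dimensional representations, and by Darmon--Rotger \cite{DR17} for self-dual tensor products of two of these. Selmer groups were bounded in the two-dimensional case in \cite{KLZ}; see \cite{BSV} for recent work on the dihedral case. Each of these proofs starts from geometric classes on a product of modular curves.

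Barrera-Salazar and Molina \cite{BM} set out to extend these results to totally real fields. They constructed triple product $p$-adic $L$-functions for weights which are unbalanced at one real place. An Artin twist is unbalanced at every real place, and there the geometric classes are missing. Over a totally real field the conjecture is known for ring class characters of CM extensions, by work of Longo, Nekov\'a\v r and others \cite{Lon,Ne12}. Loeffler--Zerbes \cite{LZ} treat Dirichlet twists over real quadratic fields under some hypotheses. As far as we know, no tetrahedral, octahedral or icosahedral case was known unless it reduces to $\Q$.

In this paper we prove the theorem of Bertolini--Darmon--Rotger over every totally real field, for curves without complex multiplication.

\subsection{Main results}

\begin{thm}\label{t:main}
Let $F\ne\Q$ be a totally real field and $E/F$ a modular elliptic curve without complex multiplication. Let $\rho:\Gal(H/F)\hookrightarrow\GL_2(\C)$ be irreducible and totally odd. Suppose that $L(E,\rho,1)\neq0$. Then:
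\begin{itemize}
\item[(i)] $\mathrm{Hom}_{\Gal(H/F)}(\rho,E(H)\otimes\C)=0$.
\item[(ii)] If $\rho$ is not self-dual, the $\rho$-isotypic part of $\mathrm{Sel}_{p^\infty}(E/H)$ vanishes for a set of primes $p$ of positive density. So does that of the $p$-primary Tate--Shafarevich group.
\end{itemize}
\end{thm}

There is no condition on the degree of $F$ or on the conductors. A self-dual $\rho$ is induced from a ring class character of a CM extension, and (i) is then contained in \cite{Ne12}. So we only have to prove (ii).

The theorem also gives cases of the four-dimensional problem. No self-duality is required, and the base field may be $\Q$.

\begin{cor}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$. Let $\rho_1,\rho_2$ be totally odd two-dimensional Artin representations. Suppose that $\rho_2$ is induced from a totally real quadratic extension $M/F$ over which $\rho_1$ is irreducible. If $L(E,\rho_1\otimes\rho_2,1)\ne0$, then no constituent of $\rho_1\otimes\rho_2$ occurs in $E(\overline F)\otimes\C$.
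\end{cor}

Indeed, $\rho_1\otimes\mathrm{Ind}\,\psi=\mathrm{Ind}(\rho_1|_M\otimes\psi)$, and Theorem \ref{t:main} applies over $M$.

We now describe the proof. The curve lies in a Hida family $\ff$, and $\rho$ modulo $p$ lifts to a Hida family $\fg$. We restrict Hida's $p$-adic $L$-function of the pair to the edge of the critical strip. This function is congruent to a normalization of $L(E,\rho,1)$, so it is a unit for large $p$. Over a cyclic totally real extension of $F$ the two families define an endoscopic family on a definite unitary group in four variables. The $L$-function appears in the denominator of the Ichino--Ikeda formula. Its zeros therefore produce congruences, and hence Selmer classes for some abelian twist of $\ff\otimes\fg$ (Theorem \ref{t:zeros}).

A unit has no zeros, so we create one by raising the level of $\ff$ at a prime $\fq$. The Euler factor at $\fq$ forces a curve of zeros on the new family. Because the original function was a unit, this curve has integral slope. The Selmer class along the curve has the same slope in the local cohomology at $\fq$. If the original Selmer group is non-zero, we can choose $\fq$ so that no such class has integral slope. Before doing so we raise the level of $\fg$, in order to rule out the unwanted abelian twists.

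Several ingredients come from earlier work. The passage from congruences to Selmer classes is Ribet's \cite{Rib}. It was applied to Rankin--Selberg products over $\Q$, through Yoshida lifts, in \cite{AK,BDS,HP}. Periods on definite unitary groups are interpolated in \cite{HY,Liu}. Isolating a divisor by the variables on which it depends is an idea of Skinner--Urban \cite{SU}. The auxiliary primes are of the kind used in \cite{Ram,BD}, and we choose them as in \cite{MR}.

\subsection{About the hypotheses}

We use Serre's open image theorem, which is why $E$ has no complex multiplication. The primes in (ii) are described in Hypothesis \ref{h:p}, and we say nothing about the others. We do not treat a general $\rho_1\otimes\rho_2$. Our method would need a cyclotomic variable in the totally unbalanced triple product $p$-adic $L$-function.

The deepest results that we quote are the multiplicity formula for generic parameters of unitary groups \cite{KMSW} and the Ichino--Ikeda formula \cite{BCZ}. Our theorem depends on the endoscopic classification in the same way as they do.

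\part{Background}

\section{Basic notations}\label{s:notation}

We fix $E$ and $\rho$ as in Theorem \ref{t:main}(ii). Let $\fn$ be the conductor of $E$ and $f_E$ its newform. Let $g_\rho$ be the newform of parallel weight one attached to $\rho$ \cite{PS}, and put $\delta=\det\rho$. We fix a CM quadratic extension $K\not\subset H$ of $F$, with character $\eta$. Let $S_0$ be the set of primes of $F$ which divide $\fn$ or the different, or which ramify in $HK$.

We write $q_v$ for the norm of a prime $v$, $\Fr_v$ for an arithmetic Frobenius and $c$ for a complex conjugation. The $p$-adic cyclotomic character is $\ep=\omega\wep$, with $\omega$ its Teichm\"uller part. The representation $\rho_h$ of an eigenform $h$ is normalized so that $\mathrm{tr}\,\rho_h(\Fr_v)$ is the Hecke eigenvalue. For $V$ unramified at $v$ we put
\[
\Eul_v(V)=\det(1-q_v^{-1}\Fr_v\mid V).
\]

\begin{hyp}\label{h:p}
The prime $p$ splits completely in $HK(\mu_{[H:F]})$, we have $a_\fp(E)\not\equiv0,\pm1\pmod p$ for all $\fp\mid p$, and $p$ is large in terms of $E$, $\rho$ and $K$.
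\end{hyp}

These primes have positive density, by the theorems of Chebotarev and Serre. We fix $\C\simeq\overline\Q_p$ and a finite extension $\cK/\Q_p$, with integers $\cO$ and uniformizer $\varpi$. We enlarge $\cK$ when necessary. The representation $\rho$ is defined over $\Z_p$, and we put $\bar V=E[p]\otimes\bar\rho$. Since $p$ is large we may assume:
\begin{itemize}
\item[(a)] $G_{HK}\to\mathrm{Aut}\,E[p]$ is onto, $E[p]$ has conductor $\fn$, and $p\nmid q_v(q_v^2-1)$ for $v\in S_0$;
\item[(b)] $H^2(F_v,\bar V)=0$ for $v\in S_0$;
\item[(c)] the ring of flat deformations of $E[p]$ with determinant $\ep$, unramified outside $\fn p$, is $\Z_p$.
\end{itemize}
Property (b) holds by local duality, because $E$ has finite torsion over a local field. The ring in (c) is finite and flat over $\Z_p$, and its points are modular \cite{KW,Kis}. It is reduced by \cite[Theorem B]{NT}. Its points come from newforms of weight two and bounded level, and for large $p$ only $f_E$ occurs. This gives (c).

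The character $\omega\delta$ is totally even of order $p-1$. Let $F_1$ be the totally real field that it cuts out, and put $K_1=KF_1$. The group of characters of $\Gal(K_1/F)$ is
\[
X=\langle\omega\delta\rangle\times\langle\eta\rangle .
\]
By (a), each $\bar V\chi$ with $\chi\in X$ is absolutely irreducible over $\Fp$. Since $\rho\not\simeq\rho^\vee$ and $K\not\subset H$, the modules $\bar V$, $\bar V\eta$ and their Cartier duals are pairwise non-isomorphic.

\section{Trilinear products for $\GL_2$}\label{s:tri}

In this section we recall Rankin's method and the effect of stabilization at one prime.

Let $f,g$ be Hilbert newforms of parallel weights $k>l\ge1$, unramified outside a finite set $S\supset S_0$. Let $g^{[S]}$ be obtained from $g$ by deleting the Fourier coefficients of index not prime to $S$. Put $\theta=\det\rho_f/(\ep\det\rho_g)$.

Let $\cE_\theta$ be the Eisenstein series of weight $k-l$, with Hecke eigenvalues $1+\theta(v)$, defined by the following section at $s=(k-l)/2$. Outside $S$ the section is spherical. At $v\in S$ it is supported on $B(F_v)K_1(v^m)$, with $m$ large, and equals $1$ on $K_1(v^m)$. The series is holomorphic, also for $k-l=2$, because $F\ne\Q$. We scale it so that its Fourier coefficients are the products of the local Whittaker values, which are $\sum_{\mathfrak d\mid\mathfrak a}\theta(\mathfrak d)$ outside $S$. At $v\in S$ these values are finite sums of values of $\theta_v$, with coefficients in $\Z[1/q_v,\mu_{q_v^\infty}]$.

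Let $\Tr$ be the trace down to the level of $f$, on forms with the character of $f$. By unfolding, the coefficient of $f$ in $\Tr(g^{[S]}\cE_\theta)$ is
\begin{equation}\label{e:rankin}
c_S(f,g)=c_{k,l,\theta}\,\frac{L^S\bigl(\tfrac{k-l}2,\pi_f^\vee\times\pi_g\bigr)}{\langle f,f\rangle},\qquad c_{k,l,\theta}\neq0 .
\end{equation}
The Euler factor of this $L$-value at $v\notin S$ is $\Eul_v(\rho_f^\vee\otimes\rho_g(1))^{-1}$. In particular $c_{S_0}(f_E,g_\rho)$ is a non-zero algebraic number independent of $p$. We assume that $p$ is large enough for it to be a $p$-adic unit.

The next lemma is a form of the computations in \cite[\S4]{DR14} and \cite[\S3.3]{BM}.

\begin{lemma}\label{l:stab}
Let $v\notin S$. Let $\alpha,\beta$ and $b_1,b_2$ be the Hecke roots of $f$ and $g$ at $v$, with $\beta\ne\alpha,q_v\alpha$. Let $f_\alpha$ be the stabilization of $f$ with $U_v$-eigenvalue $\alpha$, and put $C=c_S(f,g)/\bigl((1-\beta/\alpha)(1-\beta/q_v\alpha)\bigr)$. The coefficients of $f_\alpha$ in $\Tr(g^{[S]}\cdot(1-V_v)\cE_\theta)$ and in $\Tr(g^{[S\cup\{v\}]}\cE_\theta)$ are respectively
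\[
C\prod_j(1-b_j/\alpha)\qquad\text{and}\qquad C\prod_j(1-b_j/\alpha)(1-\theta(v)b_j/\alpha).
\]
\end{lemma}

\begin{proof}
Write $g,\cE,U,V$ for $g^{[S]},\cE_\theta,U_v,V_v$, and let $\lambda(h)$ be the coefficient of $f_\alpha$ in $\Tr\,h$. We have $\lambda U=\alpha\lambda$, $V(h_1h_2)=Vh_1\cdot Vh_2$ and $U(h_1\cdot Vh_2)=Uh_1\cdot h_2$. Put $Z_0=\lambda(g\cE)=c_S(f,g)/(1-\beta/\alpha)$, $Z_1=\lambda(Vg\cdot\cE)$ and $Z_2=\lambda(g\cdot V\cE)$. Then
\[
\alpha Z_1=(1+\theta(v))Z_0-\theta(v)Z_2,\qquad \alpha Z_2=(b_1+b_2)Z_0-b_1b_2Z_1 .
\]
The two coefficients are $Z_0-Z_2$ and $Z_0-\alpha^{-1}\lambda(Ug\cdot U\cE)$. Solving the system and using $\alpha\beta=q_vb_1b_2\theta(v)$ gives the formulas.
\end{proof}

\part{$p$-adic families}

\section{Families for $\GL_2$ and Selmer groups}

In this section we introduce the Hida families, the auxiliary primes and the Selmer complexes.

\subsection{Hida families}\label{ss:fam}

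Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $F$. Put $\Lambda=\cO[[\Gamma]]$, with tautological character $\xi$. A \emph{point} of a complete local $\cO$-algebra is a continuous $\overline\Z_p$-valued point. Points carry the $p$-adic topology. \emph{General} means outside a proper Zariski closed subset. A point of a finite $\Lambda$-algebra is \emph{classical} if $\xi$ specializes there to a character of finite order.

Let $\ff$ be the ordinary family through $f_E$ \cite{Wi}. We write its Galois representation as $T_\ff\otimes\wep\xi$, with $\det T_\ff=\ep$. The curve $E$ corresponds to $\xi=\wep^{-1}$, and the classical points have parallel weight $4$. By (c), $\ff$ has coefficients in $\Lambda$, and $T_\ff$ is the universal ordinary deformation of $E[p]$ of this shape unramified outside $\fn p$. At $\fp\mid p$ we denote by $T^-_\ff$ its rank one quotient, on which inertia acts through $\wep^{-1}\xi^{-1}$.

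\begin{defi}
An \emph{auxiliary pair} $(S,\fg)$ consists of a finite set $S\supset S_0$ of primes not above $p$ and a primitive ordinary family $\fg$ with the following properties. Its coefficient ring $\bJ$ is a normal domain, finite over a second copy of $\Lambda$ with character $\xi'$. It is unramified outside $Sp$, and Steinberg at some prime of $S$. Its Galois representation is $T_\fg\otimes\wep\xi'$, where $T_\fg$ lifts $\bar\rho$ and $\det T_\fg=\delta\wep^{-1}$.
\end{defi}

The classical points of $\fg$ have parallel weight $2$. We put $A=\Lambda\hat\otimes\bJ$ and $T=T_\ff\otimes T_\fg$. For a point $z=(x,y)$ of $A$ we write $T_z$ for the specialization and $V_z=T_z[1/p]$. At a general point, the Zariski closure of the image of each factor contains $\SL_2$. For $\fg$ this follows from the Steinberg condition.

Choose a prime $\fw_0$ whose Frobenius acts as $c$ on $H$ and with eigenvalues $2,-1/2$ on $E[p]$. Then $\Eul_{\fw_0}(\bar V)\ne0$, and $\bar\rho$ has a Steinberg lift at $\fw_0$. By \cite{BLGG} and \cite[\S3]{Gee}, $\bar\rho$ has an ordinary modular lift of weight two and determinant $\delta\wep$, which is Steinberg at $\fw_0$ and unramified outside $S_0\fw_0p$. Its Hida family gives an auxiliary pair with $S=S_0\cup\{\fw_0\}$. We call it the \emph{initial pair}.

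\subsection{Admissible primes}\label{ss:adm}

\begin{defi}
A prime $\fq\nmid Sp$, of norm $q$, is \emph{admissible} if $\omega\delta(\fq)$ has order $p-1$, $\eta(\fq)=1$, and $\Fr_\fq$ has eigenvalues $q,1$ on $E[p]$ and $1,-1$ on $\rho$.
\end{defi}

These conditions are compatible by (a). They imply that $q\not\equiv\pm1\pmod p$, that $\fq$ is inert in $F_1$, and that it splits in $K_1/F_1$.

Let $\bT_\fq$ be the ordinary $\Lambda$-adic Hecke algebra of tame level $\fn\fq$ with the character of $\ff$, localized at $E[p]$ and $U_\fq\equiv1$. It is reduced. Twisted as above, it carries a deformation of $E[p]$ with determinant $\ep$, whose traces generate it. In a suitable basis, $\Fr_\fq$ and a generator $\gamma$ of tame inertia act by
\[
\begin{pmatrix}qa^{-1}&0\\0&a\end{pmatrix},\qquad\begin{pmatrix}1&N\\0&1\end{pmatrix},\qquad\text{with }a\equiv1\text{ and }(a-1)N=0 .
\]
Universality gives $\bT_\fq/N=\Lambda$. Hence $N$ generates $\bT_\fq$ over $\Lambda$. Since $\Lambda$ is normal,
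\begin{equation}\label{e:mono}
\bT_\fq=\Lambda[N]/(N\phi(N))
\end{equation}
for a monic polynomial $\phi$, which divides $a-1$. The component $N=0$ is $\ff$. The other components are Steinberg at $\fq$, and $a=1$ on them. We call them \emph{$\fq$-new}. The zeros of $\phi(0)\in\Lambda$ are the \emph{crossing points} of $\fq$.

We need one local computation. Let $v\nmid p$, and let $\Fr_v$ and $\gamma$ act on a tame module of rank two by $\mathrm{diag}(q_vu,u)$ and $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$. Suppose that $q_vu-1$ and $u-q_v$ are invertible. Then every class in $H^1$ has a cocycle with $\Fr_v\mapsto(0,c_f)$ and $\gamma\mapsto(c_s,0)$. The relation $\Fr_v\gamma=\gamma^{q_v}\Fr_v$ gives
\begin{equation}\label{e:local}
(u-1)\,c_s=N\,c_f .
\end{equation}
When $u=1$ and $N=0$, the numbers $c_f$ and $c_s$ are the unramified and singular coordinates of the class.

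\subsection{Rigidity}

Let $r$ be the restriction to $G_{F_1}$ of $T_\ff$, of $T_\fg^\vee$, or of a $\fq$-new family. In each case $\det r=\ep$. Fix a finite set $\Sigma$ of primes containing $S$ and the bad primes of $r$. We call a point $x$ \emph{rigid} if $r_x$ has no non-trivial first order deformation with determinant $\ep$ which is unramified outside $\Sigma p$ and ordinary with unchanged inertial characters.

\begin{lemma}\label{l:rigid}
A general point is rigid.
\end{lemma}

\begin{proof}
At a classical point such a deformation is de Rham. Since the local components of the form are generic, it gives a class in $H^1_f(F_1,\Ad^0r_x)$. This group is zero for every Hilbert newform of regular weight without complex multiplication \cite[Theorem B]{NT}. The space of these deformations is computed from finitely generated cohomology modules, which commute with specialization outside a finite set. So its dimension is constant outside a finite set, and hence zero.
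\end{proof}

We will apply this to lifts $r'$ of $r_x|_{G_{K_1}}$ to $\cK[[t]]$ such that $r'^c\simeq r'^\vee(1)$ and $\det r'=\ep$ on inertia at $p$. Class field theory gives $\det r'=\ep$, so $r'^c\simeq r'$. Hence $r'$ extends uniquely to a lift of $r_x$. At a rigid point, two such ordinary lifts with the same inertial characters, unramified outside $\Sigma p$, are therefore isomorphic.

\subsection{Choice of Frobenius elements}

Let $G_1\subset G_F$ be the kernel of $T_\ff\oplus T_\fg\oplus\eta$. By (a), some element of $G_F$ acts as $-1$ on $T_\ff$ and trivially on $T_\fg\oplus\eta$. So restriction to $G_1$ is injective on $H^1$, for coefficients in any subquotient of a specialization of $T\chi$ or of its dual.

\begin{lemma}\label{l:frob}
Let $z=(x,y)$ be a general point of $A$ and let $e=\pm1$. Let $\sigma_0\in G_F$ have eigenvalues $1,-1$ on $\rho$ and distinct eigenvalues $e\omega(\sigma_0),e$ on $E[p]$. For $\sigma$ with the same action on $E[p]$ and $HK$, let $a_\sigma\in\Lambda$ and $b_\sigma\in\bJ$ be its eigenvalues on $T_\ff$ and $T_\fg$ congruent to $e$ and $1$. We can choose $\sigma$ so that $a_\sigma-e$ has a simple zero at $x$ and $b_\sigma-1$ has a simple zero at $y$.
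\end{lemma}

\begin{proof}
Replace $\sigma_0$ by its prime-to-$p$ part. Then $a_{\sigma_0}=e$ and $b_{\sigma_0}=1$ identically. Let $G_z$ be the kernel of $T_{\ff,x}\oplus T_{\fg,y}\oplus\eta$. The derivative of each family at our point is a class in $H^1(G_F,\Ad^0)$. It is non-zero because the traces on inertia at $p$ vary. The Lie algebra of $G_F/G_z$ is reductive and has no invariants in $\Ad^0$, so $H^1(G_F/G_z,\Ad^0)=0$. Thus each derivative restricts to a homomorphism on $G_z$ whose image spans $\Ad^0$. Its diagonal entry in an eigenbasis of $\sigma_0$ is then a non-zero homomorphism. Choose $h\in G_z$ outside the two kernels, and put $\sigma=\sigma_0h$.
\end{proof}

The conclusion is unchanged if we multiply $\sigma$ by an element of $G_1$. If $\Fr_v$ is close to such an element, Hensel's lemma gives a point $z_v=(x_v,y_v)$ at which $a_{\Fr_v}-e$ and $b_{\Fr_v}-1$ have simple zeros. It has the same field of definition as $z$, and it tends to $z$ as the approximation improves.

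\subsection{Selmer complexes}\label{ss:selmer}

For $\chi\in X$, let $H^i_S(T\chi)$ be the cohomology of
\[
\mathrm{Cone}\Bigl(R\Gamma(G_{F,Sp},T\chi)\longrightarrow\bigoplus_{\fp\mid p}R\Gamma(F_\fp,T_\ff^-\otimes T_\fg\chi)\Bigr)[-1].
\]
We use the same notation after base change, and for $\fq$-new families with $S\cup\{\fq\}$ in place of $S$. We refer to \cite{Ne06} for the following facts. The complex is perfect and commutes with base change. Since $\bar V\chi$ is irreducible and $c$ has trace zero on it, the complex is represented by a square matrix in degrees $1$ and $2$. Since $a_\fp(E)\not\equiv1$, the group $H^1_S$ consists of the global classes which die in $H^1(F_\fp,T_\ff^-\otimes T_\fg\chi)$ for all $\fp\mid p$. The map
\begin{equation}\label{e:H2}
H^2_S(T_z\chi)\longrightarrow\bigoplus_{v\in S}H^2(F_v,T_z\chi)
\end{equation}
is onto. Its kernel is dual to the \emph{strict Selmer group} of the Cartier dual $W^*$ of $T_z\chi$. This group is defined by the dual condition at $p$ and by triviality at $S$.

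At classical points the target of \eqref{e:H2} is finite, by the Ramanujan property. So it is finite at general points.

\begin{defi}
A point $z$ is \emph{$\chi$-obstructed} if the target of \eqref{e:H2} is finite and the kernel is non-zero.
\end{defi}

This is a $p$-adically open condition. Indeed, both sides of \eqref{e:H2} are specializations of finitely generated $A$-modules, so their normalized lengths are continuous functions with values in $[0,\infty]$.

\section{Families for $\mathrm U(4)$}\label{s:U4}

In this section we interpolate the Gan--Gross--Prasad period along an endoscopic Hida family, and we relate its poles to Selmer groups.

\subsection{Ordinary forms and periods}\label{ss:forms}

Let $G\supset G'$ be the unitary groups of the identity hermitian matrices of sizes $4$ and $3$, relative to $K_1/F_1$. They are compact at infinity and quasi-split at every finite place. At $p$ they are products of general linear groups. Let $N_0$ and $T_0$ be the integral points of the upper unipotent group and the diagonal torus of $G_p$, and put $\tau=\mathrm{diag}(p^3,p^2,p,1)$.

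Put $\Lambda_2=\Lambda\hat\otimes\Lambda$, and define $\kappa:T_0\to\Lambda_2^\times$ by $\mathrm{diag}(t_i)\mapsto\xi(t_1/t_4)\xi'(t_2/t_3)$. We normalize class field theory and Galois representations so that, in weight $\kappa$, the graded pieces of the ordinary filtration restrict on inertia to
\begin{equation}\label{e:weights}
(\psi_1,\psi_2,\psi_3,\psi_4)=(\ep^2\xi,\ \ep\xi',\ \xi'^{-1},\ \ep^{-1}\xi^{-1}),
\end{equation}
with $\psi_4$ the quotient.

Fix a neat tame level $U$. Let $\cM$ be the ordinary part of the module of continuous functions $G(F_1)\backslash G(\mathbb A_f)/UN_0\to\Lambda_2$ which transform by $\kappa$ under $T_0$. By Hida theory it is finite free over $\Lambda_2$ and commutes with specialization \cite[\S2]{Ger}. Let $\bH\subset\mathrm{End}(\cM)$ be generated by the operators at $p$ and the spherical operators at good split places. It is reduced.

At a classical weight with $\xi^{\pm1},\xi'^{\pm1}$ distinct, $\cM$ specializes to a sum of spaces $(\pi^p)^U\otimes f_0$. Here $\pi_p$ is an irreducible principal series $I_\nu$, normalized and induced from the lower Borel subgroup $\bar B$. The vector $f_0$ is supported on $\bar BN_0$ and equals $1$ on $N_0$.

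\emph{The pairing.} Let $w_0$ be the long Weyl element, and let $J_m$ be the intersection of the integral points of $G_p$ with their conjugate by $\tau^{-m}$. Modulo an open ideal of $\Lambda_2$, and for large $m$, put
\[
[\varphi,\varphi^*]=\sum_{g\in G(F_1)\backslash G(\mathbb A_f)/UJ_m}\varphi(g)\,(U_\tau^{-m}\varphi^*)(gw_0\tau^m).
\]
Summing over $J_m/J_{m+1}$ shows that this is independent of $m$. The element $w_0\tau^m$ normalizes $J_m$, and conjugates $U_\tau$ to its adjoint up to a central element. So we obtain a perfect pairing on $\cM$.

\emph{The period.} Let $\pi'$ be an automorphic representation of $G'$ which is trivial at infinity and an unramified twist of Steinberg at $p$. Let $\varphi'\in\pi'$ be a factorizable Iwahori-fixed vector with values in $\cO$. It is ordinary.

For $\varphi\in\cM$, send the characteristic function of $\tau^mN_0\tau^{-m}n^{-1}$ to $n\tau^mU_\tau^{-m}\varphi$. This defines a measure on $N_0$ with values in forms. At the classical weights above it is the restriction of $I_\nu\simeq\pi_p$. In the same way $\varphi'$ gives a measure on $N'_0$, coming from a surjection $I_{\nu'}\to\pi'_p$.

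The group $G'_p$ has a free open orbit on the product of the two flag varieties. Choose $\zeta\in N_0\times N_0'$ in this orbit and a small open subgroup $U'_p\subset G_p'$. For $h\in U'_p$ write $\zeta h=\bar b(h)n(h)$. Let $\Phi$ be the continuous function on $N_0\times N'_0$ equal to $\kappa(\bar b(h))^{-1}$ at $n(h)$, and to zero elsewhere. Integrate $\Phi$ against the two measures and restrict the result to the diagonal $G'$. This gives a form of fixed level. Its sum over the Shimura set defines a $\Lambda_2$-linear form $P$ on $\cM$. We define $P^*$ in the same way from $\overline{\varphi'}$.

Let $\varphi_i,\varphi_i^*$ be dual bases of $\cM$. There is a unique $\bc\in\bH\otimes\mathrm{Frac}\,\Lambda_2$ such that
\begin{equation}\label{e:c}
\mathrm{tr}(\bc h)=\sum_iP(h\varphi_i)P^*(\varphi_i^*)\in\Lambda_2\qquad(h\in\bH).
\end{equation}

\subsection{Endoscopic families}\label{ss:endo}

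Fix an auxiliary pair $(S,\fg)$. Let $\ff'$ be $\ff$ or a $\fq$-new family, with normalized coefficient ring $\bI$, and put $A'=\bI\hat\otimes\bJ$. Put
\[
r_1=T_{\ff'}|_{G_{K_1}},\qquad r_2=T_\fg^\vee|_{G_{K_1}} .
\]
Then $r_1$ has inertial characters $\psi_1,\psi_4$, and $r_2$ has $\psi_2,\psi_3$. At a classical point $z$ they correspond to cuspidal representations $\Pi_1,\Pi_2$ of $\GL_2/K_1$, which are base changes from $\mathrm{PGL}_2/F_1$. So $\Pi_z=\Pi_1\boxplus\Pi_2$ is a tempered parameter of trivial weight for $G$.

By \cite[Theorem 1.7.1]{KMSW}, a member of the packet of $\Pi_z$ occurs in $L^2([G])$ if and only if the product of its local signs is trivial, and it then occurs once. The real places all contribute the same sign, and there is an even number of them. At a finite place where some $\Pi_i$ comes from a principal series, the sign is trivial. The packet there consists of the constituents of the representations induced from the packet of a Levi subgroup. At the remaining finite places the parameter is constant in the family, and the generic member has trivial sign.

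Thus the $\Pi_z$-part of $L^2([G])$ is non-zero. Its component at $S$ is induced from an unramified twist of a fixed tempered representation of finite length. The twist is determined by $r_1$ and $r_2$. The inducing data are the same for all $\ff'$, by (a).

We take $U$ small at $S$ and hyperspecial elsewhere, with one exception. If $\ff'$ is $\fq$-new, we take at $\fq$ the group $U_0(\fq)\subset\GL_4$ of integral matrices with last row $(0,0,0,*)$ modulo $\fq$. By density of classical points, $r_1\oplus r_2$ defines a homomorphism $\lambda:\bH\to A'$. We put
\[
\cP_{\ff'}=\lambda(\bc)\in\mathrm{Frac}\,A' .
\]

\begin{lemma}\label{l:pole}
Suppose that $\lambda(\bc)$ has a pole along a prime divisor $D$ of $A'[1/p]$, on which the $\psi_i$ are generically distinct. Let $z$ be a general point of $D$.
\begin{itemize}
\item[(i)] There are an arc $\iota:A'\to\cK[[t]]$ centred at $z$ and a $\Lambda_2$-homomorphism $\lambda':\bH\to\cK[[t]]$ with $\lambda'\neq\iota\lambda$, $\lambda'\equiv\iota\lambda\pmod t$ and $\lambda'(\bc)\ne0$.
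\item[(ii)] Suppose that $U$ is hyperspecial outside $\Sigma$ and that $H^1_\Sigma(V_z\chi)=0$ for all $\chi\in X$. Then the Galois representation of $\lambda'$ is $r_1'\oplus r_2'$. Here $r_i'$ is an ordinary lift of $r_{i,z}$ with the inertial characters of $\iota r_i$, and $r_i'^c\simeq r_i'^\vee(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take an arc transverse to $D$. As $z$ is general, $\bH\otimes\cK((t))$ is \'etale. We may assume that it is split, after a finite extension. Apply \eqref{e:c} to the idempotent of the local factor of $\bH\otimes\cK[[t]]$ containing $\iota\lambda$. We find that the sum of the $\lambda'(\bc)$ over all $\lambda'\equiv\iota\lambda$ is integral. The term $\iota\lambda(\bc)$ is not, so some other term is non-zero.

(ii) Let $r$ be the semisimple representation of $G_{K_1}$ attached to $\lambda'$. It is unramified outside $\Sigma p$ and satisfies $r^c\simeq r^\vee(1)$. Above $p$ it has a filtration with inertial characters \eqref{e:weights}. These facts follow by interpolation from classical points, as in \cite[\S\S2.7, 3.1]{Ger}. If $r$ is reducible, it has the stated form.

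Suppose that $r$ is irreducible. By Ribet's lemma it has a lattice whose reduction is a non-split extension of $r_{2,z}$ by $r_{1,z}$. At each prime above $p$, this reduction has a quotient with inertial character $\psi_4$. That character does not occur in $r_{2,z}$, so the extension splits locally after push-out to $r_{1,z}^-$. Since $\mathrm{Hom}(r_{2,z},r_{1,z})=V_z$, Shapiro's lemma gives a non-zero element of $\bigoplus_\chi H^1_\Sigma(V_z\chi)$. This is a contradiction.
\end{proof}

If the level at $\fq$ is $U_0(\fq)$, inertia above $\fq$ acts unipotently with $\mathrm{rank}(\gamma-1)\le1$ at classical points. These conditions are trace identities, so they also hold for $r$.

\subsection{Interpolation property}

We say that a formula holds \emph{in the stable range} if it holds for all but finitely many classical $y$ and, for each of them, for all but finitely many classical $x$. Such points are Zariski dense. We write $L^{Sp}$ for an $L$-function without its factors at $S$, $p$ and infinity.

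\begin{prop}\label{p:II}
In the stable range,
\[
\cP_{\ff'}(x,y)\cdot L^{Sp}(1,\Pi_1\times\Pi_2^\vee)=a_{\ff'}(x)\,b(y)\,R(x,y).
\]
Here $a_{\ff'}$ and $b$ are functions on classical points. The function $R$ is a quotient of polynomials in the traces of $r_1$ and $r_2$ on the Weil groups at $S$, and its denominator is non-zero at classical points. Neither $b$ nor these polynomials depend on $\ff'$.
\end{prop}

\begin{proof}
At a general classical point, $\cP_{\ff'}(z)$ is the sum of the $P(\varphi_i)P^*(\varphi_i^*)$ over the $\Pi_z$-part of $\cM$. Let $\Pi'$ be the base change of $\pi'$. It is cuspidal because $\pi'_p$ is Steinberg, and it is tempered \cite{Car}. By the Ichino--Ikeda formula \cite{BCZ}, our sum is a constant times
\[
\frac{L(\frac12,\Pi_1\times\Pi')\,L(\frac12,\Pi_2\times\Pi')}{L(1,\Pi_1,\Ad)\,L(1,\Pi_2,\Ad)\,L(1,\Pi_1\times\Pi_2^\vee)}
\]
times local terms. Here $\Ad$ refers to $\mathrm U(2)$, and we omit the bad Euler factors. The local terms are sums, over dual bases, of integrals of matrix coefficients over $G'_v$. At a split place such an integral is a constant times a product $Z\cdot Z^\vee$ of two Rankin--Selberg integrals, for the Whittaker pairing \cite[Proposition 4.10]{Zh}.

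At infinity the local term is constant. At $S$ we have a family of induced representations. The Cartan decomposition and Casselman's asymptotics express the integral as a finite sum of geometric series. It is therefore a rational function of the unramified twist, regular on the unitary locus; see \cite{CF}. This is $R$.

Suppose that $\ff'$ is $\fq$-new. The only vector at $\fq$ is the newvector. Its restriction to $\GL_3$ is given by the spherical Whittaker function of the three roots of $L(s,\Pi_{z,\fq})$ \cite{Mat}. Hence $Z$ and $Z^\vee$ are the local factors of $L(\frac12,\Pi_z\times\Pi')$. The norm of the newvector is a constant times $L(1,\Pi_{z,\fq}\times\Pi_{z,\fq}^\vee)$. So the term at $\fq$ restores the Euler factors at $\fq$, up to a constant.

At $p$, the integral of $\Phi$ over the open orbit through $\zeta$ is the volume of $U'_p$. By the main theorem of \cite{LLSS}, the open orbit integral is $Z(\Phi)$ times $\prod_{i+j\le4}\gamma(\frac12,\nu_i\nu'_j)$, up to values of the characters at fixed elements. Each of these factors involves only one $\nu_i$.

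It remains to normalize the pairing at $p$. Let $M$ be the standard intertwining operator for $w_0$, and let $f_m=\tau^mU_\tau^{-m}f_0$. This vector is the characteristic function of $\tau^mN_0\tau^{-m}$ on the big cell. For large $m$,
\[
\int_{\bar B\backslash G_p}f_0\cdot M(w_0f_m)=\mathrm{vol}(N_0)\,\mathrm{vol}(\tau^mN_0\tau^{-m}),
\]
and its product with the index of $J_m$ is constant. The pairing $\int_{\bar B\backslash G_p}$ agrees with the Whittaker pairing of the Jacquet integrals \cite[Appendix A]{FLO}. The operator $M$ changes the Jacquet integral by the local coefficient \cite{Sha}. Up to signs $\nu_i(-1)$, this is $\prod_{i<j}\gamma(0,(\nu_i/\nu_j)^{\pm1})$, with a fixed choice of sign.

Now $\nu_4=\nu_1^{-1}$ depends on $x$, and $\nu_3=\nu_2^{-1}$ depends on $y$. The factors involving both come in pairs $\gamma(0,\nu_1^{\pm1}\nu_2)\gamma(0,\nu_1^{\pm1}\nu_2^{-1})$. When $\nu_1$ is sufficiently ramified compared with $\nu_2$, such a pair equals $\gamma(0,\nu_1^{\pm1})^2$, by stability of Gauss sums. So in the stable range the term at $p$ is a function of $x$ times a function of $y$.
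\end{proof}

\subsection{Choice of $\pi'$}

Let $r'$ be the Galois representation of $\pi'$, twisted to have weight zero. Consider the set of $\sigma\in G_F$ such that $\omega\delta(\sigma)$ has order $p-1$ and $\eta(\sigma)=1$. Let $\cW$ be the open subset on which $1$ is not an eigenvalue of $r'(\sigma^{p-1})$.

\begin{lemma}\label{l:BS}
Suppose that $S$ contains two primes $\mathfrak l,\mathfrak u$ which split completely in $K_1$. We can choose $\pi'$, unramified outside $Sp$, together with $\varphi'$ and $U$, so that $\cP_\ff\ne0$ and $\cW$ is dense in the set above.
\end{lemma}

\begin{proof}
We use the method of Burger and Sarnak \cite{BS}. Fix a classical point $z_0$ with $\xi^{\pm1},\xi'^{\pm1}$ distinct, and an automorphic $\pi$ with parameter $\Pi_{z_0}$, unramified outside $Sp$. Let $\varphi\in\pi$ be spherical outside $Sp$, and let $h\in G'_{p\mathfrak u}$.

Average the function $g\mapsto\varphi(gh)\overline{\varphi(g)}$ over a random walk on $\SL_4$ at a place above $\mathfrak l$. By strong approximation, these averages converge to its mean on the fibres of the determinant. The determinant $[G']\to[\mathrm U(1)]$ is onto. So $h\mapsto\langle\pi(h)\varphi,\varphi\rangle$ is a limit of convex combinations of matrix coefficients of restrictions to $[G']$ of translates of $\varphi$ at $\mathfrak l$. Hence $\pi_{p\mathfrak u}|_{G'}$ is weakly contained in the sum of the $\pi'_{p\mathfrak u}$, where $\pi'$ is unramified outside $Sp$ and occurs in the restriction of $\pi$.

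The restriction to $\GL_3$ of a tempered representation of $\GL_4$ is the unitary Gelfand--Graev representation. This weakly contains every tempered representation. So we can approximate, by components $\pi'_{p\mathfrak u}$, a representation of the following type: Steinberg above $p$, of the form $\mathrm{St}_2\boxplus\mu$ at one place of $F_1$ above $\mathfrak u$, and principal series at the others.

A split local component of $\pi'$ is tempered, or a character, or induced from a unitary character of $\GL_2\times\GL_1$. Comparing cuspidal supports, a close enough approximation is an unramified twist of Steinberg at $p$. It is then tempered, and it has the prescribed type at $\mathfrak u$. After replacing $\pi'$ by its dual, the period on $\pi\otimes\pi'$ is non-zero.

Choose $\varphi'$ and $U$ so that the local terms at $S$, which are sums of non-negative numbers, are non-zero. The term at $p$ computed above is also non-zero. So the $\Pi_{z_0}$-part of \eqref{e:c} is non-zero. By \S\ref{ss:endo}, the dimension of the $\Pi_z$-part of $\cM$ does not depend on $z$. Hence no other branch of $\bH$ passes through $z_0$, and $\cP_\ff(z_0)\ne0$.

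Now let $\sigma$ be given. Let $\mathcal N$ be the group of $k\in G_{K_1}$ with $r'(\sigma^{-i}k\sigma^i)=1$ for $0<i<p-1$. It is normal in $G_{K_1}$. It contains an open subgroup of inertia at the distinguished place above $\mathfrak u$, so $r'(\mathcal N)$ contains a transvection. The representation $r'$ is irreducible because $\pi'_p$ is Steinberg. By Clifford's theorem, the Zariski closure of $r'(\mathcal N)$ contains $\SL_3$. The same holds for every open subgroup of $\mathcal N$. Since $r'((\sigma k)^{p-1})=r'(\sigma^{p-1})r'(k)$ for $k\in\mathcal N$, there are arbitrarily small $k$ with $\sigma k\in\cW$.
\end{proof}

\part{$p$-adic $L$-functions}

\section{Rankin--Selberg $p$-adic $L$-functions}

In this section we follow Hida's construction \cite{Hi}, and we study its behaviour under level raising.

\subsection{Construction}\label{ss:constr}

Let $(S,\fg)$ be an auxiliary pair and let $\chi\in X$. Let $\fg_\chi$ be the twist of $\fg$ with Galois representation $T_\fg\otimes\wep\xi\chi$. The character of \S\ref{s:tri} for the pair $(\ff,\fg_\chi)$ is the constant $\theta=\wep\delta^{-1}\chi^{-2}$. The product $\fg_\chi^{[Sp]}\cE_\theta^{[p]}$ is a $p$-adic cusp form with coefficients in $A$. The trace at $S$ and the ordinary projector $e_{\rm ord}$ preserve integrality. So
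\[
e_{\rm ord}\Tr\bigl(\fg_\chi^{[Sp]}\cE_\theta^{[p]}\bigr)
\]
is an ordinary form of tame level $\fn$ with coefficients in $A$. Depleting $\cE_\theta$ at $p$ does not change it. The localized Hecke algebra is $\Lambda$, so the coefficient of $\ff$ is an element $\cL_\chi\in A$. We write $\cL=\cL_1$.

If $\fq$ is admissible, we may also replace $\cE_\theta$ by $(1-V_\fq)\cE_\theta$. For a $\fq$-new family $\ff'$, we denote by $\cL_\chi(\ff')$ the coefficient of $\ff'$ in the resulting form. It lies in $A'\otimes_\bI\mathrm{Frac}\,\bI$. We put $\cL_\chi(\ff)=\cL_\chi$.

\begin{prop}\label{p:unit}
For the initial pair, $\cL$ is a unit.
\end{prop}

\begin{proof}
Modulo the maximal ideal, our form is congruent to $e_{\rm ord}\Tr(g_\rho^{[Sp]}\cE_{\delta^{-1}})$. Let $\alpha_\fp$ be the unit root of $E$ at $\fp$. By \eqref{e:rankin} and Lemma \ref{l:stab}, $\cL$ is congruent to
\[
c_{S_0}(f_E,g_\rho)\,\Eul_{\fw_0}(\bar V)\prod_{\fp\mid p}\frac{(1-\alpha_\fp^{-1})^4}{(1-p\alpha_\fp^{-2})(1-\alpha_\fp^{-2})}.
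\]
Each factor is a unit.
\end{proof}

\subsection{Interpolation property}

For a classical point $z$, let $L^{Sp}(V_z\chi)$ be the $L$-value in \eqref{e:rankin} for the specializations of $\ff'$ and $\fg_\chi$, without its factors at $p$. It is a value at $s=1$, so it is non-zero \cite{Sha}. We have
\begin{equation}\label{e:artin}
\prod_{\chi\in X}L^{Sp}(V_z\chi)=L^{Sp}(1,\Pi_1\times\Pi_2^\vee).
\end{equation}

\begin{prop}\label{p:interp}
In the stable range, $\cL_\chi(\ff')(x,y)=a_{\ff',\chi}(x)\,L^{Sp}(V_{x,y}\chi)$. The factor $a_{\ff',\chi}(x)$ is non-zero and does not depend on $y$ or $S$.
\end{prop}

\begin{proof}
Put $w_m=\left(\begin{smallmatrix}0&1\\p^m&0\end{smallmatrix}\right)$, with $m$ large in terms of $x$. To extract the coefficient, we pair with the translate by $w_m$ of the contragredient newform, and divide by a number depending only on $x$. If $\ff'$ is $\fq$-new, we also translate by the Atkin--Lehner element at $\fq$. The integral unfolds, and only its factors at $p$ and $\fq$ differ from those in \eqref{e:rankin}.

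At $\fq$, the Atkin--Lehner translate of the section of $(1-V_\fq)\cE_\theta$ is supported on $B\cdot K_0(\fq)$. The local integral is then a torus integral of a Steinberg newvector against a spherical vector. It equals the local $L$-factor, up to a factor depending on $x$.

Let $\fp\mid p$. After applying $U_p$, only the values on units of the two Kirillov functions matter. We may multiply these functions by mutually inverse characters of the units, at the cost of a sign. So we may assume that the Eisenstein section is the characteristic function of $N(\Z_p)$ on the big cell. The Kirillov function $W$ of the second form is then a tame character on $\Z_p^\times$.

The translate of this section by $w_m^{-1}$ is supported on $B\cdot K_0(p^m)$. Up to a factor depending on $x$, the local integral is therefore a Mellin transform of $w_m^{-1}W$. By the local functional equation it is $\epsilon(\frac12,\pi_{y,\fp}\otimes\mu)^{\pm1}$, again up to such a factor. Here $\pi_y$ is attached to $T_{\fg,y}$, and $\mu$ is a character which depends only on $x$ and $\chi$ and has the conductor of $\xi_x$. When $\mu$ is sufficiently ramified, this $\epsilon$-factor depends only on $\mu$ and the central character of $\pi_y$. That character is constant, because $\det T_\fg$ is.
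\end{proof}

\subsection{Level raising}

Let $\fq$ be admissible. Let $b\in\bJ$ be the eigenvalue of $\Fr_\fq$ on $T_\fg$ congruent to $1$, and put $P_\fq=b/a-1\in\bT_\fq\hat\otimes\bJ$.

\begin{prop}\label{p:raise}
There is an element
\begin{equation}\label{e:Lq}
\cL^\fq=P_\fq\,\cL+N\,\cG_\fq,\qquad\cG_\fq\in\bT_\fq\hat\otimes\bJ,
\end{equation}
with the following property. On each $\fq$-new family, $\cL_1(\ff')$ is the product of $\cL^\fq$, a unit, and a non-zero element of $\mathrm{Frac}\,\bI$.

Suppose that $a-1$ has a simple zero at a point $x$ of $\ff$, and that $P_\fq\cL$ does not vanish identically on $\{x\}\times\mathrm{Spec}\,\bJ$. Then the completed local ring of $\bT_\fq$ at $x$ is $\cK[[a-1,N]]/((a-1)N)$.
\end{prop}

\begin{proof}
The form of level $\fn\fq$ defines a $\Lambda$-linear map $\bT_\fq\to A$. Put $\Psi=N\phi(N)$. By \eqref{e:mono} this map is $h\mapsto\mathrm{tr}(h\cL^0/\Psi'(N))$ for some $\cL^0\in\bT_\fq\hat\otimes\bJ$. The coefficient of each component is the image of $\cL^0/\Psi'(N)$.

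On $N=0$, Lemma \ref{l:stab} gives this coefficient. Let $b'\equiv-1$ be the other eigenvalue on $T_\fg$. Then
\[
\frac{\cL^0|_{N=0}}{\phi(0)}=\cL\cdot\frac{(1-b/a)(1-b'/a)}{(1-qa^{-2})(1-a^{-2})}=u_1\,\frac{P_\fq\,\cL}{a-1},\qquad u_1\in A^\times .
\]
Since $\phi$ divides $a-1$, the quotient $u_2=(a-1)|_{N=0}/\phi(0)$ lies in $\Lambda$. It is non-zero by the Ramanujan property. The element $\cL^\fq=u_1^{-1}u_2\cL^0$ has the required properties.

Under the last hypothesis, the coefficient of $\ff$ has a pole at $x$. So $\phi(0)$ vanishes at $x$, and $\bT_\fq$ has at least two branches there. Its completed local ring is a quotient of $\cK[[a-1,N]]/((a-1)N)$, hence equal to it.
\end{proof}

The same kind of pole raises the level of $\fg$.

\begin{lemma}\label{l:raiseg}
Let $y$ be a general point of $\bJ$ at which $\xi'$ has infinite order. Let $\fw\nmid Sp$ be a prime whose Frobenius acts as $c$ on $H(\mu_p)$ and has the eigenvalue $1$ on $T_{\fg,y}$. Then there are an auxiliary pair $(S\cup\{\fw\},\fg')$, Steinberg at $\fw$, and a point $y'$ with $T_{\fg',y'}\simeq T_{\fg,y}$.
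\end{lemma}

\begin{proof}
Repeat \S\ref{ss:constr} with $\fg$ in place of $\ff$ and $g_\rho$ in place of $\fg_\chi$, so that $\theta=\omega^{-1}\xi'^2$. Let $C\in\mathrm{Frac}\,\bJ$ be the coefficient of $\fg$. At a point of large weight $k\equiv1\pmod{p-1}$ and level prime to $p$, the $L$-value in \eqref{e:rankin} is a convergent Euler product. The factors at $p$ in Lemma \ref{l:stab} are non-zero, by their complex absolute values. So $C\ne0$. We exclude the zeros and poles of $C$. We also exclude the points where $\fg$ meets another branch of its tame level.

Put $w=q_\fw$. The other eigenvalue of $\Fr_\fw$ on $T_{\fg,y}$ is $\delta\wep^{-1}(\fw)=w^{-1}$. So the Hecke roots of $\fg$ at $y$ are $\alpha=-\xi'_y(\fw)$ and $\beta=w\alpha$. Stabilize the Eisenstein series at $\fw$. By Lemma \ref{l:stab}, the coefficient of $\fg_\alpha$ becomes
\[
C\,\frac{1-\alpha^{-2}}{(1-\beta/\alpha)(1-\beta/w\alpha)} .
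\]
This has a pole at $y$, because $\xi'_y(\fw)$ has infinite order. So another branch, with level $\Gamma_0(\fw)$ at $\fw$, meets $\fg_\alpha$ at $y$. By our exclusions it is new at $\fw$.
\end{proof}

\subsection{Slopes}

The element $\cG_\fq$ is defined up to a multiple of $\phi(N)$. So $\cG_\fq(x,y)$ is well defined when $x$ is a crossing point of $\fq$.

\begin{defi}
The pair $(S,\fg)$ has \emph{integral slopes} at $z$ if $\cL(z)\ne0$ and the following holds for some neighbourhood of $z$ and some $\epsilon>0$. If $\fq$ is admissible, $(x,y)$ lies in the neighbourhood, $x$ is a crossing point of $\fq$ and $|P_\fq(x,y)|<\epsilon$, then
\[
|\cG_\fq(x,y)|\le|\cL(x,y)| .
\]
\end{defi}

This is an open condition. By Proposition \ref{p:unit}, the initial pair has integral slopes everywhere.

\begin{lemma}\label{l:persist}
Let $(S,\fg)$ and $(S\cup\{\fw\},\fg')$ be auxiliary pairs with $T_{\fg',y'}\simeq T_{\fg,y}$. We allow $\fg'=\fg$. Put $z=(x,y)$ and $z'=(x,y')$, and suppose that $\Eul_\fw(V_z\chi)\ne0$.
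\begin{itemize}
\item[(i)] $H^1_{S\cup\{\fw\}}(V_{z'}\chi)=H^1_S(V_z\chi)$. If $z$ is $\chi$-obstructed, so is $z'$.
\item[(ii)] If $\chi=1$ and the first pair has integral slopes at $z$, then the second has integral slopes at $z'$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The hypothesis implies that $H^1(F_\fw,V_z\chi)$ is unramified, that $H^2(F_\fw,T_z\chi)$ is finite, and that $H^1_{\rm ur}(F_\fw,W^*)=0$. So neither $H^1$ nor the strict Selmer group changes.

(ii) We mark the objects of the second pair with a prime. The depleted forms of $\fg'$ at $y'$ and of $\fg$ at $y$ coincide. By Proposition \ref{p:interp}, adding $\fw$ to $S$ multiplies $\cL^\fq$ by the Euler factor at $\fw$. Write this factor as $\Eul_0+N\Eul_1$, with $\Eul_0\in A$ and $\Eul_1\in\bT_\fq\hat\otimes\bJ$. For a crossing point $x_1$, comparing values at $(x_1,y')$ and $(x_1,y)$ gives
\[
\cL'=\Eul_0\,\cL,\qquad\cG'_\fq=\Eul_0\,\cG_\fq+P_\fq\,\cL\,\Eul_1 .
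\]
So $|\cG'_\fq|\le|\cL'|$ at $(x_1,y')$, if $x_1$ is near $x$ and $|P_\fq|$ is small. The elements $\cG'_\fq$ and $P'_\fq$ are integral, so they are equicontinuous as $\fq$ varies. Since $\cL'(z')\neq0$, the inequality persists in a neighbourhood of $z'$ which does not depend on $\fq$.
\end{proof}

\section{Zeros and Selmer groups}

In this section we compare the two interpolation formulas.

Let $(S,\fg)$ be an auxiliary pair. Suppose that $S$ contains two primes which split completely in $K_1$, and that $H^1_S(V_z\chi)=0$ for general $z$ and all $\chi\in X$. Choose $\pi'$ as in Lemma \ref{l:BS}. Let $\cU$ be a dense Zariski open set of points $z=(x,y)$ of $A$ at which:
\begin{itemize}
\item $\cP_\ff$, the $\cL_\chi$, and the numerator and denominator of $R$ are regular and non-zero;
\item $H^1_S(V_z\chi)=0$ for all $\chi\in X$;
\item $x$ and $y$ are rigid for $S$, and the $\psi_i$ are distinct.
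\end{itemize}
Note that $\cU$ and $\cW$ are chosen before $\fq$.

Let $\fq$ be admissible with $\Fr_\fq\in\cW$. Let $z=(x_0,y_0)\in\cU$ be a point at which $a-1$ and $b-1$ have simple zeros. By Proposition \ref{p:raise} there is a unique $\fq$-new family $\ff'$ through $x_0$. The functions $N$ and $P_\fq=b-1$ are local parameters of $A'$ at $z$. By \eqref{e:Lq}, the zero locus of $\cL^\fq$ is smooth at $z$, with parameter $N$. Let $D$ be its component through $z$. On $D$ we have
\begin{equation}\label{e:slope}
b-1=-N\,\cG_\fq/\cL .
\end{equation}

\begin{lemma}\label{l:nonzero}
We have $\cP_{\ff'}\ne0$.
\end{lemma}

\begin{proof}
Let $\cP_0$ be the function $\lambda(\bc)$ for the old family $\ff$, formed at level $U_0(\fq)$. We first show that it has a pole along $x=x_0$.

Let $I$ be the unramified principal series of $\GL_4(F_{1,\fq})$ with the Satake parameters of the family, and $I^\vee$ its contragredient. For a compact open subgroup $U_\fq$, let $J(U_\fq)$ be the sum of the $Z(f_i)Z^\vee(f_i^\vee)$ over dual bases of the $U_\fq$-invariants. The integrals are formed with Jacquet integrals and the spherical vector of $\pi'_\fq$. By the Ichino--Ikeda formula,
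\[
\cP_0=\cP_\ff\cdot J(U_0(\fq))/J(\GL_4(\cO_{F_1,\fq})).
\]

Consider a general point of $x=x_0$. There $I$ has length two, and its generic constituent is induced from $\mathrm{St}_2$ and two unramified characters. Since $\Fr_\fq\in\cW$, no Satake parameter of $\pi'_\fq$ equals $1$. So $Z$ and $Z^\vee$ are regular at this point. The generic constituent is a quotient of one of $I,I^\vee$ and a subrepresentation of the other, and it carries both Jacquet integrals. Hence $J$ specializes to the corresponding sum for this constituent. That sum is zero for the maximal compact subgroup. For $U_0(\fq)$ it is non-zero, by the newvector formula. This gives the pole.

Apply Lemma \ref{l:pole} to this pole, with $\Sigma=S\cup\{\fq\}$. At a general point of $x=x_0$ the Euler factors at $\fq$ are non-zero, so all the groups $H^1_\Sigma$ vanish. We obtain $\lambda'\ne\iota\lambda$ with $\lambda'(\bc)\neq0$ and Galois representation $r'_1\oplus r_2'$. The ratio of the Frobenius eigenvalues of $r_2$ above $\fq$ is general, so $r_2'$ is unramified there. By rigidity, $r_2'=\iota r_2$.

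The representation $r_1'$ extends to $G_{F_1}$. Consider the ring of ordinary deformations of $T_{\ff,x_0}|_{G_{F_1}}$ with determinant $\ep$, unramified outside $\Sigma p$, and with weight varying in $\Lambda$. There is a single prime above $\fq$, and $x_0$ is rigid. So this ring is generated by the weight and $N$. It satisfies the relation $(a_1-1)N=0$, where $a_1$ is a Frobenius eigenvalue with $a_1\equiv a^{p-1}\pmod N$. Hence it is a quotient of a node. It maps onto the completed local ring of $\bT_\fq$, which is a node, so the two rings are equal.

Thus $r_1'$ comes from an arc on $\ff$ or on $\ff'$. The first case is excluded because $\lambda'\ne\iota\lambda$. So $\lambda'(\bc)$ is a specialization of $\cP_{\ff'}$.
\end{proof}

\begin{thm}\label{t:zeros}
For some $\chi\in X$, the group $H^1_{S\cup\{\fq\}}(T_{\ff'}\otimes T_\fg\chi)$ is non-zero after base change to the generic point of $D$.
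\end{thm}

\begin{proof}
For $\ff''\in\{\ff,\ff'\}$ put
\[
Q_{\ff''}=R^{-1}\,\cP_{\ff''}\prod_{\chi\in X}\cL_\chi(\ff'').
\]
Both functions are non-zero. By Propositions \ref{p:II} and \ref{p:interp} and by \eqref{e:artin}, in the stable range each is a function of $x$ times the same function of $y$. By Zariski density,
\[
Q_{\ff'}(x',y)\,Q_\ff(x,y_1)=Q_{\ff'}(x',y_1)\,Q_\ff(x,y)
\]
identically. Take $x=x_0$ and a general $y_1$. Then $Q_{\ff'}(x',y)$ is the product of a non-zero meromorphic function of $x'$ and the function $Q_\ff(x_0,y)$.

The latter is regular and non-zero at $y_0$, because $z\in\cU$. The coordinate $x'$ is not constant on $D$. So $Q_{\ff'}$ has neither a zero nor a pole along $D$. The same holds for $R$, which takes the same value at $z$ on the two families. Each $\cL_\chi(\ff')$ is regular along $D$, and $\cL_1(\ff')$ vanishes there. Therefore $\cP_{\ff'}$ has a pole along $D$.

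Suppose that the theorem is false. At a general point of $D$, Lemma \ref{l:pole} gives $\lambda'\ne\iota\lambda$ with representation $r'_1\oplus r'_2$. By Lemma \ref{l:rigid} applied to $\ff'$, we have $r_1'=\iota r_1$. This representation is ramified above $\fq$, and the total monodromy has rank at most one. So $r'_2$ is unramified above $\fq$. The $y$-coordinate of our point is general or equal to $y_0$, and in both cases it is rigid. Hence $r_2'=\iota r_2$. Since the $\psi_i$ are distinct, the Galois representation determines $\lambda'$. So $\lambda'=\iota\lambda$, a contradiction.
\end{proof}

\section{Proof of the main theorem}

\begin{thm}\label{t:residual}
For the initial pair, $H^1_S(\bar V)=0$.
\end{thm}

\begin{proof}
Suppose not. Then $H^2_S(\bar V)\ne0$, while $H^2(F_v,\bar V)=0$ for all $v\in S$. So every point of the initial pair is $1$-obstructed, and the pair has integral slopes everywhere. We will change the pair several times. We always keep a non-empty $p$-adically open set $\Omega$ on which these two properties hold.

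\medskip\noindent\emph{Step 0: changing the pair.}
Let $z\in\Omega$ be general, with $\xi'$ of infinite order, and let $e=\pm1$. Apply Lemma \ref{l:frob} with $\sigma_0=c$. Choose a prime $\fw$, of norm $w$, with $\Fr_\fw$ close to an element of $G_1\sigma$. At $z_\fw\in\Omega$, Frobenius has eigenvalues $ew,e$ on $T_\ff$ and $1,w^{-1}$ on $T_\fg$. Its eigenvalues on $V_{z_\fw}\chi$ are therefore
\begin{equation}\label{e:eig}
e\chi(c)\cdot(w,\ 1,\ 1,\ w^{-1}).
\end{equation}
Lemma \ref{l:raiseg} gives a pair $(S',\fg')$, with $S'=S\cup\{\fw\}$, and a point $z'=(x_\fw,y')$ with the same representation as $z_\fw$.

For general $x$, all the factors $\Eul_\fw(V_{x,y_\fw}\chi)$ are non-zero. By Lemma \ref{l:persist}, the new pair again has a set $\Omega$. By the same lemma and semicontinuity, the generic rank of $H^1(T\chi)$ does not increase for any $\chi$.

Suppose that $\chi(c)=e$. At $\fw$, the new family $T\chi$ is the sum of two modules of rank two, one for each eigenline of $T_\ff$. Let $Y$ be the summand with eigenvalues $w,1$ at $z'$. Near $z'$ it has the form considered in \eqref{e:local}. Here $u-1$ is a non-zero function of $x$ which vanishes at $x_\fw$. The monodromy $N$ is a non-zero function on $\fg'$ which vanishes at $y'$.

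\medskip\noindent\emph{Step 1: we may assume that all generic ranks are zero.}
Suppose that $H^1_S(T\chi)$ has generic rank $n>0$, and take $e=\chi(c)$. The strict Selmer group of the dual also has generic rank $n$. Choose classes $s$ and $s^*$ in these two groups, defined near $z$ and non-zero at $z$. Their values on $G_1$ span the irreducible representations $V_z\chi$ and $(V_z\chi)^\vee(1)$.

So we can choose the element of $G_1\sigma$, and then $\fw$, in such a way that two conditions hold at $z_\fw$. First, the component of $s$ in $Y$ has $c_f\ne0$. Second, $s^*$ pairs non-trivially with the singular quotient of $H^1(F_\fw,V_{z_\fw}\chi)$, which is a line by \eqref{e:eig}. By the second condition and reciprocity, $H^1_{S'}(V_{z'}\chi)=H^1_S(V_{z_\fw}\chi)$. This space has dimension $n$.

Suppose that the new generic rank is still $n$. Then the cohomology is locally free at $z'$, so $s$ lifts to the curve $x=x_\fw$. On this curve $u=1$ and $N\ne0$. Equation \eqref{e:local} then gives $c_f=0$, a contradiction. So the rank drops. After finitely many such changes, all the generic ranks are zero.

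\medskip\noindent\emph{Step 2: we may assume that the points of $\Omega$ are also $\eta$-obstructed.}
Apply Step 0 with $e=\eta(c)=-1$. By \eqref{e:eig} we have $\Eul_\fw(V_{z_\fw})\ne0$. By Lemma \ref{l:persist}, both properties for the trivial character hold near $z'$.

On the other hand $H^2(F_\fw,V_{z'}\eta)\ne0$, so $H^2_{S'}(V_{z'}\eta)\ne0$. The determinant of the Selmer complex of $T\eta$ therefore vanishes on a curve through $z'$. Near $z'$ the local groups $H^2(F_v,V\eta)$ vanish for all $v\in S'$, except at the isolated point $u=1$, $N=0$. So the other points of this curve near $z'$ are $\eta$-obstructed. We replace $\Omega$ by a neighbourhood of one of them.

Finally, we add to $S$ two primes which split completely in $K_1$. By Lemma \ref{l:persist} this preserves all our properties, after shrinking $\Omega$. Theorem \ref{t:zeros} now applies.

\medskip\noindent\emph{Step 3: choice of $\fq$.}
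Fix a general $z\in\Omega\cap\cU$, defined over $\cO$. Apply Lemma \ref{l:frob} with $e=1$ and with $\sigma_0$ in the class which defines admissible primes. At $z$, the element $\sigma$ has an eigenline $\ell^-\subset T_z$ with eigenvalue $1$. It has an eigenline $\ell^+$ with eigenvalue $\ep(\sigma)$. Both eigenvalues are simple modulo $\varpi$.

Let $\chi\in\{1,\eta\}$ and put $W_\chi=V_z\chi/T_z\chi$. The Selmer complex of $V_z\chi$ is acyclic, so the connecting map
\[
\partial:H^1_S(W_\chi)\longrightarrow H^2_S(T_z\chi)
\]
is an isomorphism of finite groups. For $\sigma'\in G_1\sigma$, evaluate dual Selmer classes at $\sigma'$ and pair with a fixed generator of $\ell^+$. By duality this defines an element $d_\chi(\sigma')\in H^2_S(T_z\chi)$.

We claim that we can choose $\sigma'$ so that, for both characters, the class $s_\chi=\partial^{-1}d_\chi(\sigma')$ satisfies
\begin{equation}\label{e:choice}
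s_\chi(\sigma')\ne0\quad\text{in }W_\chi/(\sigma-1)W_\chi .
\end{equation}
Consider the two groups $H^1_S(W_\chi)$ and the two strict Selmer groups. Their four residual coefficient modules are irreducible and pairwise non-isomorphic. So the restrictions to $G_1$ of the four groups cut out linearly disjoint extensions. A non-zero class in any of them has a non-zero component on the relevant eigenline at some element of $G_1$. The strict Selmer groups are non-zero, because $z$ is obstructed. So we can first arrange that $d_1(\sigma')$ and $d_\eta(\sigma')$ are non-zero. We can then change $\sigma'$, without changing these two elements, so that \eqref{e:choice} holds. This proves the claim.

Since $\cW$ is dense and open, there is an admissible $\fq$ with $\Fr_\fq\in\cW$ as close to $\sigma'$ as we like. Then $z_\fq\in\Omega\cap\cU$ is an $\cO$-point close to $z$. Suppose that $\varpi^n$ kills $H^2_S(T_z\chi)$. The groups $H^1_S(W_\chi)$ and $H^2_S(T_z\chi)$, the map $\partial$ and the duality depend only on $T_z/\varpi^{2n}$. So we may identify them with the same objects at $z_\fq$. We may also assume that $d_\chi(\Fr_\fq)=d_\chi(\sigma')$, and that $s_\chi$ has non-zero localization at $\fq$. From now on we work at $z_\fq$.

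\medskip\noindent\emph{Step 4: the contradiction.}
Theorem \ref{t:zeros} gives $\chi\in X$ and a class over the local ring of $D$ at $z_\fq$. The Selmer complex lies in degrees $1$ and $2$. So after dividing by a power of $N$, this class specializes to a non-zero element
\[
k\in H^1_{S\cup\{\fq\}}(V_{z_\fq}\chi).
\]
Since $z_\fq\in\cU$, the class $k$ is ramified at $\fq$. Hence $q$ is one of the Frobenius eigenvalues $\chi(\fq)\cdot(q,1,qb',b')$, where $b'=-\wep(\fq)^{-1}$. As $\chi(\fq)$ is a root of unity and $\wep(\fq)$ is not, we get $\chi(\fq)=1$. Since $\omega\delta(\fq)$ has order $p-1$, this means that $\chi\in\{1,\eta\}$.

The local cohomology at $\fq$ comes from the tensor product of $T_{\ff'}$ with the $b$-eigenline of $T_\fg$. Apply \eqref{e:local} along $D$ with $u=b$, and use \eqref{e:slope}. This gives $c_f=-(\cG_\fq/\cL)\,c_s$. Scale $k$ so that $c_s=1$. Since the slopes are integral at $z_\fq$, we get $c_f\in\cO$. So the localization of $k$ at $\fq$ comes from $H^1(F_\fq,T_{z_\fq}\chi)$.

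Let $\bar k$ be the image of $k$ in the cohomology of $W_\chi$. It is trivial at $\fq$, so it lies in $H^1_S(W_\chi)$. Consider the exact triangle which compares the Selmer complexes for $S$ and $S\cup\{\fq\}$. Its connecting map anticommutes with $\partial$. Hence $\partial\bar k$ is, up to sign, the image in $H^2_S(T_{z_\fq}\chi)$ of the singular part of $k$. By Poitou--Tate duality, this image is a unit multiple of $d_\chi(\Fr_\fq)$. So $\bar k$ is a unit multiple of $s_\chi$. But $s_\chi$ is not trivial at $\fq$. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $p$ satisfy Hypothesis \ref{h:p}. Since $p\nmid[H:F]$, the group
\[
(\mathrm{Sel}_p(E/H)\otimes\bar\rho)^{\Gal(H/F)}
\]
embeds in $H^1(G_{F,Sp},\bar V)$. At $\fp\mid p$, a Kummer class maps to an unramified class with coefficients in the \'etale quotient of $E[p]$. This class is zero because $a_\fp(E)\not\equiv1$. So the group lies in $H^1_S(\bar V)$, and it vanishes by Theorem \ref{t:residual}. As $E(H)[p]=0$, the $\rho^\vee$-isotypic part of $\mathrm{Sel}_{p^\infty}(E/H)$ vanishes too.

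The value $L(E,\rho^\vee,1)$ is the complex conjugate of $L(E,\rho,1)$, so the same argument applies to $\rho^\vee$. This proves (ii), and hence (i) when $\rho$ is not self-dual. The self-dual case of (i) is in \cite{Ne12}.
\end{proof}

\end{document}
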